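# Hardy space estimates for the $p$-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stress field $|\nabla u|^{p-2}\nabla u$ has integrable first derivatives when $\Delta_pu$ belongs to the Hardy space $H^1(\mathbb R^d)$, for all $1<p<\infty$ and $d\ge2$. More generally, the $H^q$ norms of $\Delta_pu$ and of the gradient of the stress field are comparable for all $q\le1$ close enough to one. This is the nonlinear form of the Fefferman–Stein endpoint of Calderón–Zygmund theory, and for $q<1$ it covers data that are not measures. The proof measures the solution by percentiles modulo affine functions, and the datum by percentiles of a cancellative maximal function. It also uses a stability theorem: if the data are bounded in $L^1$ and tend to zero as distributions, the limit solution is $p$-harmonic.

## 1. Introduction

The second derivatives of a solution of $\Delta u=f$ are singular integrals of $f$. They lie in $L^q$ when $f$ does, $1<q<\infty$, and in weak $L^1$ when $f$ is integrable [CZ]. For the $p$-Laplace equation in dimension $d\ge2$, with $1<p<\infty$,
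$$\Delta_pu:=\operatorname{div}V=f,\qquad V:=A(\nabla u),\qquad A(\xi):=|\xi|^{p-2}\xi,\tag{1.1}$$
there is no representation formula, and the gradient of the *stress field* $V$ takes the place of the Hessian. Cianchi and Maz'ya [CM] proved that $f\in L^2$ implies $\nabla V\in L^2$, and asked for a theory in other function spaces. For measure data and $p>2-1/d$, Avelin, Kuusi and Mingione [AKM] obtained $V\in W^{s,1}_{\rm loc}$ for all $s<1$. Very recently, De Filippis, Kuusi and Mingione [DKM] extended the classical Hessian bounds of [CZ], including the weak type $(1,1)$ inequality, to the stress field.

However, the $L^1$ norm of $f$ does not control that of $\nabla V$, see Example 9.1. For the Laplacian the remedy is cancellation, and the endpoint estimate is $\|\nabla^2u\|_{H^q}\sim\|\Delta u\|_{H^q}$, $q\le1$, where $H^q$ is the real Hardy space [FS]. This can be proved one atom at a time, which is impossible for a nonlinear equation. This article establishes the Hardy space endpoint for (1.1).

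### 1.1. The Hardy space endpoint

The simplest case of Theorems A and B below is the following.

**Theorem I.** *Let $f\in H^1(\mathbb R^d)$, and let $u\in W^{1,p}_{\rm loc}(\Omega)$ solve (1.1) in an open set $\Omega$. Then $V\in W^{1,1}_{\rm loc}(\Omega)$. If $\Omega=\mathbb R^d$ and $\nabla u\in L^p(\mathbb R^d)$, then*
$$\|V\|_{L^{d/(d-1)}}+\|\nabla V\|_{L^1}\lesssim\|\nabla V\|_{H^1}\sim\|f\|_{H^1}.$$

For instance, if $f=\det Dv$ with $Dv\in L^d(\mathbb R^d)$, then $\|\nabla V\|_{L^1}\lesssim\|Dv\|_{L^d}^d$, by [CLMS].

The main difficulty appears when $p<d$. The usual comparisons with $p$-harmonic functions need $f$ to be small either in the dual energy norm or in total variation. A highly concentrated atom of unit mass is small in neither sense.

### 1.2. Percentiles modulo polynomials

Conde-Alonso, Lorist and Rey [CLR] replaced the averages of sparse domination by percentiles of smooth maximal functions. Di Plinio [DP] applied these percentiles to the input minus a polynomial adapted to each cube, and compared the polynomials of different cubes at points where the maximal function is small. A percentile disregards a small set, so it detects a concentrated atom only through its far field.

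We borrow the language of percentiles, and compare polynomials for the solution in a similar way. A percentile Poincaré inequality shows that $u$ is close to its Taylor polynomial near each point where a maximal function of $\nabla V$ is at most $J$. Where that maximal function exceeds $J$, we replace $u$ by a patchwork of these polynomials. The new function solves (1.1) with an integrable datum, whose mass is controlled by percentiles alone. All the structure of $f$ hidden in the exceptional set has been removed.

### 1.3. Methods and organization

The new datum is bounded in $L^1$ but is small only as a distribution. Theorem C shows that this suffices for $p$-harmonic approximation: sources and sinks of the limit cannot occupy the same place, because of the strong minimum principle. The same replacement linearizes the equation where $V$ is far from zero. A stopping argument combines the two approximations into a level set inequality which can be absorbed in $L^q$ for $q$ near one.

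Section 2 fixes the notation, Section 3 states the results and discusses previous work, and Section 4 collects auxiliary lemmas. Theorem C is proved in Section 5. Section 6 constructs the polynomial replacement, Section 7 derives the two approximations, and Section 8 proves Theorems A and B. Section 9 contains an example and open questions.

## 2. Percentiles and maximal functions

### 2.1. Notation

*Constants.* Implied constants depend on $d$ and $p$, and also on $q$ when an $H^q$ norm appears. Other dependences are stated. We write $s'=s/(s-1)$ and $s^*=ds/(d-s)$, and fix exponents depending only on $d,p$:
$$b:=\max\{1,p'-1\},\qquad \max\Big\{\frac d{d+1},\frac b{b+1}\Big\}<r<1,\qquad 1<t<r^*.$$

*Cubes.* Cubes have sides parallel to the axes, and are closed unless they are dyadic or declared open. The sidelength of $Q$ is $\ell(Q)$, and $aQ$ is its concentric dilate. The parent of a dyadic cube $R$ is $\widehat R$. If $R\subsetneq S$ are dyadic, then $3R\subseteq2S$.

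*Averages and percentiles.* The mean of $g$ on $Q$ is $g_Q$, and
$$\langle g\rangle_{s,Q}:=|Q|^{-1/s}\|g\|_{L^s(Q)},\qquad\langle g\rangle_Q:=\langle g\rangle_{1,Q}.$$
The upper percentile $g^{*,Q}(\theta)$ is the least $s\ge0$ with $|Q\cap\{|g|>s\}|\le\theta|Q|$. The uncentered maximal operator over cubes is $\mathrm M$.

*Truncations.* Let $T_\kappa(s):=\max\{-\kappa,\min\{s,\kappa\}\}$. If $w$ is finite a.e. and all $T_\kappa w$ belong to $W^{1,p}$, then $\nabla w$ is the field equal to $\nabla T_\kappa w$ on $\{|w|<\kappa\}$.

### 2.2. The Calderón maximal function

For a locally integrable field $U$ and a cube $P$, let
$$X(U;Q):=\ell(Q)^{-1}\langle U-U_Q\rangle_Q,\qquad\mathcal N_PU(x):=\sup_{x\in Q\subseteq P}X(U;Q),$$
and let $\mathcal NU$ be the supremum over all cubes. This function goes back to Calderón, and its relation with Hardy–Sobolev spaces is studied in [Mi, KS]. It controls the smooth maximal function of $\nabla U$, since
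$$|\langle\partial_jU,\varphi\rangle|\le\ell(Q)^{d+1}\|\nabla\varphi\|_\infty X(U;Q),\qquad\varphi\in C_c^\infty(Q).\tag{2.1}$$
Hence $\|\nabla U\|_{H^q}\lesssim\|\mathcal NU\|_{L^q}$. By mollification, (2.1) also shows that $U\in W^{1,1}$ on any subcube of $P$ where $\mathcal N_PU$ is integrable, and that $|\operatorname{div}U|\lesssim\mathcal N_PU$ a.e. when $\operatorname{div}U$ is a function. Conversely, $\mathcal N_PU\lesssim\mathrm M(\mathbf 1_P\nabla U)$ by the Poincaré inequality.

Telescoping gives, at Lebesgue points $x,y\in P$ and for $x\in Q\subseteq P$,
$$\langle U-U(x)\rangle_Q\lesssim\ell(Q)\,\mathcal N_PU(x),\qquad|U(x)-U(y)|\lesssim|x-y|\big(\mathcal N_PU(x)+\mathcal N_PU(y)\big).\tag{2.2}$$
We use Hajłasz's embedding [H, Theorem 8.7]. If $I$ is a cube of $\mathbb R^n$, $0<s<n$, and $|v(x)-v(y)|\le|x-y|(g(x)+g(y))$ for $x,y\in I$ outside a null set, then
$$\inf_c\,\langle v-c\rangle_{\frac{ns}{n-s},I}\le C(n,s)\,\ell(I)\langle g\rangle_{s,I}.\tag{2.3}$$

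## 3. Main results

### 3.1. Local and global estimates

**Theorem A.** *There is $q_0=q_0(d,p)<1$ with the following property. Let $q_0<q\le1$ and $f\in H^q(\mathbb R^d)$, and let $u\in W^{1,p}_{\rm loc}(\Omega)$ solve (1.1) in $\Omega$. Then, for every cube $Q$ with $2Q\subset\Omega$,*
$$\|\mathcal N_{2Q}V\|_{L^q(Q)}\lesssim\|f\|_{H^q}+|Q|^{1/q}X(V;2Q).$$

**Theorem B.** *Let $q_0<q\le1$, $\nabla u\in L^p(\mathbb R^d)$ and $f=\Delta_pu\in L^1\cap H^q(\mathbb R^d)$. Then*
$$\|V\|_{L^{q^*}}\lesssim\|\mathcal NV\|_{L^q}\sim\|\nabla V\|_{H^q}\sim\|f\|_{H^q}.\tag{3.1}$$

The finiteness of the energy and of $\|f\|_{L^1}$ is only qualitative. It is removed by passing to solutions obtained as limits of approximations.

**Corollary B.1.** *Let $q_0<q\le1$ and $f\in H^q(\mathbb R^d)$. There are functions $u_k$ with $\nabla u_k\in L^p(\mathbb R^d)$ such that $\Delta_pu_k\to f$ in $H^q$ and $A(\nabla u_k)\to V$ in $L^1_{\rm loc}$, where $\operatorname{div}V=f$ and $V$ satisfies (3.1).*

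### 3.2. Stability

**Theorem C.** *Let $P$ be an open cube, $u_k\in W^{1,p}(P)$, $V_k:=A(\nabla u_k)$ and $f_k:=\operatorname{div}V_k$. Assume that $V_k$ and $f_k$ are bounded in $L^1(P)$, and that $f_k\to0$ as distributions. For each $0<\theta<1$, a subsequence of $V_k$ converges in $L^1(\theta P)$ to $A(\nabla h)$, where $h\in W^{1,p}(\theta P)$ is $p$-harmonic.*

### 3.3. Relation with previous work

*Second order estimates.* Guarnotta and Mosconi [GM] formulate the conjecture that $f\in L^m_{\rm loc}$ is equivalent to $V\in W^{1,m}_{\rm loc}$, and prove it for $m$ near two. The closest results to ours are those of [AKM, DKM] recalled above. Theorem I replaces fractional and weak type conclusions by integrability of $\nabla V$, under an assumption which is also necessary for $\nabla V\in H^1$. Balci, Diening and Weimar [BDW] allow integrability exponents below one, for smoothness less than one and in spaces compactly embedded in $L^{p'}$. We know of no earlier $H^q$ estimate for $\nabla V$, $q\le1$, when $p\ne2$.

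*Estimates below the energy exponent.* The natural integrability of $V$ is $L^{p'}$. Iwaniec and Sbordone [IS] and Lewis [L] go slightly below it, while Colombo and Tione [CT] construct irregular very weak solutions near $L^1$. For $p<d$ and $q<1$, the exponent in (3.1) satisfies $q^*<d'<p'$, so it lies below even the threshold for measure data. Our replacement is a second order, nonlinear variant of the Lipschitz truncation used in [L].

*Approximation and stability.* Passing from local approximation to level set inequalities follows Caffarelli and Peral [CP]. The alternative between degenerate and nondegenerate cubes is classical, see [D, AKM]. Approximation for data of small total variation appears in [KM]. The stability theorem of [DMOP] requires the positive and negative parts of the data to converge separately, whereas in Theorem C they may have the same nonzero limit. Formula (5.4) is modelled on the renormalized solutions of [DMOP], and [KKT] treats the related case of $p$-superharmonic functions.

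## 4. Auxiliary lemmas

Let $\varpi(z,s):=(|z|+s)^{p'-2}s$ for $z\in\mathbb R^d$ and $s>0$. Since $A^{-1}(z)=|z|^{p'-2}z$, for $K\ge1$ we have
$$|\zeta-\xi|\sim\varpi\big(A(\xi),|A(\zeta)-A(\xi)|\big),\qquad K^{\min\{1,p'-1\}}\le\frac{\varpi(z,Ks)}{\varpi(z,s)}\le K^b.\tag{4.1}$$
Also $\varpi(z,s)\sim\varpi(z',s)$ if $|z-z'|\lesssim s$. For a unit vector $\nu$, let $\mathsf A_\nu:=I+(p-2)\nu\otimes\nu$. If $\xi\ne0$, $\nu=\xi/|\xi|$ and $|\zeta|\lesssim|\xi|$, Taylor's formula gives
$$\big|A(\zeta)-A(\xi)-|\xi|^{p-2}\mathsf A_\nu(\zeta-\xi)\big|\lesssim\frac{|A(\zeta)-A(\xi)|^2}{|A(\xi)|}.\tag{4.2}$$

Weak solutions of (1.1) with locally bounded $f$ are of class $C^1$ [D, T] and satisfy $V\in W^{1,2}_{\rm loc}$ [CM, Theorem 2.1]. We also use the *iteration lemma* [G, Lemma 6.1]: if $\varphi\ge0$ is bounded on $[\rho_0,\rho_1]$ and $\varphi(\rho)\le\frac12\varphi(\rho')+a_1(\rho'-\rho)^{-N}+a_2$ for all $\rho<\rho'$, then $\varphi(\rho_0)\le C_N(a_1(\rho_1-\rho_0)^{-N}+a_2)$.

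**Lemma 4.1.** *Let $r\le q\le1$ and $f\in H^q(\mathbb R^d)$. There are fields $U_\nu\in L^{q^*}(\mathbb R^d)$, $|\nu|=1$, with $\operatorname{div}U_\nu=f$ and $\operatorname{curl}\mathsf A_\nu^{-1}U_\nu=0$, such that*
$$\Gamma:=\sup_{|\nu|=1}\mathcal NU_\nu\qquad\text{satisfies}\qquad\|\Gamma\|_{L^q}\lesssim\|f\|_{H^q}.$$

*Proof.* Let $k_\nu:=\mathsf A_\nu\nabla E_\nu$, where $E_\nu$ is the fundamental solution of $\operatorname{div}\mathsf A_\nu\nabla$. This kernel is smooth off the origin and homogeneous of degree $1-d$, uniformly in $\nu$. By the atomic decomposition [S2, Chapter III], $f=\sum c_ja_j$ with $\sum|c_j|^q\lesssim\|f\|_{H^q}^q$, where $a_j$ has mean zero, is supported in a cube $Q_j$, and $|a_j|\le|Q_j|^{-1/q}$. Set $U_\nu:=\sum c_j\,k_\nu*a_j$. By subadditivity and scaling, it suffices to treat one atom $a$ on the unit cube centered at the origin.

We have $|k_\nu*a(y)|\lesssim(1+|y|)^{-d}$, which gives the $L^{q^*}$ bound, and $|\nabla(k_\nu*a)(y)|\lesssim|y|^{-d-1}$ for large $|y|$. Use the gradient bound on cubes much smaller than $|x|$ and the size bound on the others. This gives $\mathcal N(k_\nu*a)(x)\lesssim|x|^{-d-1}\log|x|$ for large $|x|$, and the $q$-th power of this function is integrable at infinity.

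The multiplier of $a\mapsto\nabla(k_\nu*a)$ is $\mathsf A_\nu\zeta\otimes\zeta/(\mathsf A_\nu\zeta\cdot\zeta)$, and its derivatives in $\nu$ are bounded. The Sobolev embedding in $\nu$ and Plancherel's theorem give $\|\sup_\nu|\nabla(k_\nu*a)|\|_{L^2}\lesssim1$. Thus $\sup_\nu\mathcal N(k_\nu*a)$ is bounded in $L^2$, which handles bounded $x$. ∎

**Lemma 4.2.** *Let $h$ be $p$-harmonic in the interior of $\frac52S$, and $W:=A(\nabla h)$. For all $z\in\mathbb R^d$,*
$$\ell(S)\langle\nabla W\rangle_{2,2S}+\langle W-z\rangle_{2,2S}\lesssim\langle W-z\rangle_{\frac52S}.$$

*Proof.* Let $\ell(S)=1$. Where $W\ne0$, the function $h$ is smooth and $\nabla W=\mathsf A_\nu\Sigma$ with $\Sigma$ symmetric. There
$$\operatorname{tr}\big((\nabla W)^2\big)=|\mathsf A_\nu^{1/2}\Sigma\mathsf A_\nu^{1/2}|^2\gtrsim|\nabla W|^2.$$
On $\{W=0\}$ we have $\nabla W=0$ a.e. Since $\operatorname{div}W=0$,
$$\operatorname{tr}\big((\nabla W)^2\big)=\sum_{i,j}\partial_i\partial_j\big[(W-z)_i(W-z)_j\big].$$
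Testing with a cutoff gives $\|\nabla W\|_{L^2(\rho S)}\lesssim(\rho'-\rho)^{-1}\|W-z\|_{L^2(\rho'S)}$ for $2\le\rho<\rho'\le\frac94$. Conclude with the interpolation inequality $\|g\|_2\le\eta\|\nabla g\|_2+C\eta^{-d/2}\|g\|_1$, $0<\eta\le1$, and the iteration lemma. ∎

The next lemma is the classical estimate of [B+].

**Lemma 4.3.** *Let $D$ be a cube or a ball, and let zero be a median of $w$ on $D$. Assume $\|\nabla T_\kappa w\|_{L^p(D)}^p\le m\kappa$ for all $\kappa>0$. Then, for some $t_0=t_0(d,p)>1$ and with constants depending also on $D$ and $m$,*
$$|D\cap\{|w|\ge\kappa\}|\lesssim\kappa^{-(p-1)d'},\qquad\big\||\nabla w|^{p-1}\big\|_{L^{t_0}(D)}\lesssim1.$$

*Proof.* The first bound is the Sobolev–Poincaré inequality in $L^{pd'}$ for $T_\kappa w$. It gives $|\{|\nabla w|^{p-1}>s\}|\lesssim\kappa^{-(p-1)d'}+\kappa s^{-p'}$. Optimizing in $\kappa$ yields the bound $s^{-\gamma}$, with $\gamma=pd'/(1+(p-1)d')>1$. ∎

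## 5. Weakly vanishing data

This section proves Theorem C. Fix $\theta<\theta'<1$ and $\Omega:=\theta'P$. Except in Lemma 5.2, constants may depend on $\Omega$, $P$ and the sequence. Let $\mathcal L$ be the class of Lipschitz, piecewise $C^1$ functions on $\mathbb R$ which are constant near $+\infty$ and near $-\infty$. Subtracting constants, we assume that zero is a median of each $u_k$ on $\Omega$.

### 5.1. Compactness

For $\phi\in\mathcal L$,
$$\operatorname{div}(\phi(u_k)V_k)=\phi'(u_k)|\nabla u_k|^p+\phi(u_k)f_k.\tag{5.1}$$
Apply this to a primitive of $|\phi'|$, and test with a cutoff equal to one on $\Omega$. The result is $\int_\Omega|\phi'(u_k)||\nabla u_k|^p\lesssim\|\phi'\|_{L^1}$. So (5.1) has $L^1(\Omega)$ norm $\lesssim\|\phi\|_\infty+\|\phi'\|_{L^1}$. Approximating indicators by trapezoids, we obtain
$$\int_\Omega|\nabla T_\kappa u_k|^p\lesssim\kappa,\qquad\big|\operatorname{div}(\mathbf 1_I(u_k)V_k)\big|(\Omega)\lesssim1\tag{5.2}$$
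for all $\kappa>0$ and all bounded intervals $I$. In particular, $\Delta_pT_\kappa u_k$ is a measure of bounded total variation.

By Lemma 4.3 and Rellich's theorem, along a subsequence $u_k\to u$ a.e., with $u$ finite a.e., and $T_\kappa u_k\rightharpoonup T_\kappa u$ in $W^{1,p}(\Omega)$. Boccardo and Murat [BM] proved that $\nabla v_k\to\nabla v$ in measure whenever $v_k\rightharpoonup v$ in $W^{1,p}$ and $\Delta_pv_k$ is bounded as a measure. Applying this to the truncations shows that $V_k\to V:=A(\nabla u)$ in measure. The convergence holds in $L^1(\Omega)$ by Lemma 4.3.

Hence $\operatorname{div}V=0$. Moreover (5.2) holds for $u$ and $V$, since $V=0$ a.e. on each level set of $u$. It remains to prove that $u\in W^{1,p}_{\rm loc}(\Omega)$.

### 5.2. The limit equation

Suppose that $\mathbf G\in L^{p'}(\Omega)$ and that $\operatorname{div}\mathbf G$ is a finite measure. This measure vanishes on sets of zero $p$-capacity [BGO], and every $W^{1,p}$ function has Lebesgue points outside such a set [Z, §3.3]. By mollification,
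$$\operatorname{div}(v\mathbf G)=\nabla v\cdot\mathbf G+\bar v\operatorname{div}\mathbf G,\qquad v\in W^{1,p}\cap L^\infty(\Omega),\tag{5.3}$$
where $\bar v$ is the Lebesgue value of $v$. At the common Lebesgue points of the functions $T_\kappa u$, $\kappa\in\mathbb N$, define $\bar u\in[-\infty,\infty]$ by $T_\kappa\bar u=\overline{T_\kappa u}$. Sets defined in terms of $\bar u$ consist of such points.

By (5.2), along a sequence $j\to\infty$ the measures $j^{-1}|\nabla u|^p\mathbf 1_{\{j<\pm u<2j\}}\,dx$ converge weakly to finite measures $\sigma^\pm\ge0$ on $\Omega$.

**Lemma 5.1.** *Let $I$ be $\mathbb R$ or an open half-line, and $V_I:=\mathbf 1_I(u)V$. There is a finite signed measure $\mu_I$, carried by the set where $\bar u$ is finite and lies in the closure of $I$, such that for all $\phi\in\mathcal L$*
$$\operatorname{div}(\phi(u)V_I)=(\phi'\mathbf 1_I)(u)|\nabla u|^p+\phi(\bar u)\mu_I-(\phi\mathbf 1_I)(+\infty)\,\sigma^++(\phi\mathbf 1_I)(-\infty)\,\sigma^-.\tag{5.4}$$

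*Proof.* The field $\mathbf 1_{\{|u|<N\}}V_I$ belongs to $L^{p'}$, and its divergence $\mu_N$ has total variation $\lesssim1$. If $\phi$ is supported in $(-N,N)$, then (5.3) gives
$$\operatorname{div}(\phi(u)V_I)=(\phi'\mathbf 1_I)(u)|\nabla u|^p+\phi(\bar u)\mu_N.$$
So the restrictions of $\mu_N$ to $\{|\bar u|<N\}$ are consistent. They define a finite measure $\mu_I$ carried by $\{|\bar u|<\infty\}$, and (5.4) holds for compactly supported $\phi$. Choosing $\phi$ to vanish on $I$ identifies the carrier.

For general $\phi$, apply this to $\phi S_j$, where $S_j=1$ on $[-j,j]$ and $S_j$ decreases linearly to zero at $\pm2j$. Then let $j\to\infty$. ∎

Taking $I=\mathbb R$ and $\phi=1$, and using $\operatorname{div}V=0$, we get
$$\mu_{\mathbb R}=\sigma^+-\sigma^-.\tag{5.5}$$

### 5.3. A minimum principle

The next lemma rests on Moser's logarithmic estimate. Here $B_\rho$ is the ball of radius $\rho$ about a fixed point.

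**Lemma 5.2.** *For every $\eta>0$ there is $\varepsilon=\varepsilon(d,p,\eta)>0$ with the following property. Let $w\ge0$ be finite a.e., have truncations in $W^{1,p}(B_4)$, and vanish on at least half of $B_2$. Let $\sigma,\tau\ge0$ be measures such that, for all $\phi\in\mathcal L$,*
$$\big|\operatorname{div}(\phi(w)A(\nabla w))-\phi'(w)|\nabla w|^p+\phi(+\infty)\sigma\big|\le\|\phi\|_\infty\,\tau\quad\text{as measures on }B_4.\tag{5.6}$$
*If $\int_{B_4}|\nabla w|^{p-1}+\sigma(B_4)\le1$ and $\tau(B_4)\le\varepsilon$, then $\int_{B_2}|\nabla w|^{p-1}+\sigma(B_1)\le\eta$.*

*Proof.* Let $\zeta$ be a cutoff supported in $B_4$ and equal to one on $B_2$. Testing (5.6) with $\zeta$, for $\phi=T_\kappa$, gives $\int_{B_2}|\nabla T_\kappa w|^p\lesssim\kappa$. By Lemma 4.3, $|\nabla w|^{p-1}$ is bounded in $L^{t_0}(B_2)$.

Let $\delta^{p-1}=\varepsilon$, and take $\phi(s):=(\delta+\min\{s,\kappa\})^{1-p}-(\delta+\kappa)^{1-p}$ for $s\ge0$, constant for $s\le0$. Then $\phi(+\infty)=0$ and $0\le\phi\le1/\varepsilon$. Testing with $\zeta^p$ gives
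$$(p-1)\int_{\{w<\kappa\}}\frac{\zeta^p|\nabla w|^p}{(\delta+w)^p}\le p\int_{\{w<\kappa\}}\frac{\zeta^{p-1}|\nabla w|^{p-1}}{(\delta+w)^{p-1}}|\nabla\zeta|+1.$$
By Young's inequality, $\nabla\log(1+T_\kappa w/\delta)$ is bounded in $L^p(B_2)$. The logarithm vanishes on half of $B_2$, so the Poincaré inequality yields $|B_2\cap\{w\ge\kappa\}|\lesssim\log^{-p}(1+\kappa/\delta)$. Hölder's inequality on $\{w<\kappa\}$ and on $\{w\ge\kappa\}$ now gives
$$\int_{B_2}|\nabla w|^{p-1}\lesssim\kappa^{1/p'}+\log^{-p/t_0'}(1+\kappa/\delta).$$
With $\kappa=\sqrt\delta$, this tends to zero with $\varepsilon$. Finally, (5.6) with $\phi=1$ gives $\sigma(B_1)\lesssim\int_{B_2}|\nabla w|^{p-1}+\varepsilon$. ∎

### 5.4. Proof of Theorem C

*The measures $\sigma^\pm$ vanish.* Suppose that $\omega:=\sigma^++\sigma^-\ne0$. For $\kappa\in\mathbb N$, let
$$w^\pm:=(\pm u-\kappa)_+,\qquad\tau_\kappa:=|\mu_{(\kappa,\infty)}|+|\mu_{(-\infty,-\kappa)}|.$$
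By Lemma 5.1, $w^\pm$ satisfies (5.6) with $\sigma^\pm$ and $\tau_\kappa$, and $\tau_\kappa$ is carried by $Z_\kappa:=\{\kappa\le|\bar u|<\infty\}$. By the differentiation theorem for Radon measures, $\omega$-almost every $x$ has the following properties, the balls being centered at $x$ and $\rho\to0$.

1. $\liminf\rho^{-d}\omega(B_\rho)>0$.
2. $\sigma^\pm(B_\rho)/\omega(B_\rho)\to\beta^\pm$, where $\beta^++\beta^-=1$.
3. If $\beta^+\ne\beta^-$, then $\bar u(x)$ is defined and finite. This follows from (5.5).
4. If $x\notin Z_\kappa$, then $\tau_\kappa(B_\rho)/\omega(B_\rho)\to0$.

Fix such a point. Choose $\kappa>|\bar u(x)|$ if $\bar u(x)$ is finite, and $\kappa=1$ otherwise. Then $x\notin Z_\kappa$.

For each small $\rho$ there is a sign $s$ such that $\beta^s\ge\frac12$ and $w^s$ vanishes on at least half of $B_{2\rho}$. If $\beta^+=\beta^-$, this holds because $w^+w^-=0$. Otherwise $x$ is a Lebesgue point of $T_\kappa u$ with value in $(-\kappa,\kappa)$, so both $w^\pm$ vanish on most of $B_{2\rho}$.

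Set
$$\Xi^\pm(\rho):=\omega(B_\rho)+\frac1\rho\int_{B_\rho}|\nabla w^\pm|^{p-1}.$$
The functions $\rho\,\Xi^\pm(\rho)$ are nondecreasing, and their product $\Pi(\rho)$ is at least $c\rho^{2d+2}$ for small $\rho$. Hence $\Pi(4\rho)\le4^{2d+3}\Pi(\rho)$ along a sequence $\rho\to0$. Along this sequence, for both signs,
$$\Xi^\pm(4\rho)\le4^{2d+2}\,\Xi^\pm(\rho).\tag{5.7}$$
On the other hand, $\tau_\kappa(B_{4\rho})=o(\Xi^s(4\rho))$ by property 4. After rescaling, Lemma 5.2 gives
$$\frac1\rho\int_{B_{2\rho}}|\nabla w^s|^{p-1}+\sigma^s(B_\rho)=o(\Xi^s(4\rho)).$$
Since $\omega(B_\rho)\le3\sigma^s(B_\rho)$ for small $\rho$, this contradicts (5.7). Thus $\sigma^\pm=0$, and (5.4)–(5.5) give
$$\operatorname{div}(\phi(u)V)=\phi'(u)|\nabla u|^p,\qquad\phi\in\mathcal L.\tag{5.8}$$

*The energy is locally finite.* Let $D'\Subset D\subseteq\Omega$ be open cubes. Suppose that $\int_{D\cap\{|u|>\kappa\}}|V|=O(\kappa^{-\gamma})$ as $\kappa\to\infty$, for some $\gamma\ge0$. This holds for $\gamma=0$. By (5.8) with $\phi=T_{2\kappa}-T_\kappa$, and then by the Sobolev–Poincaré inequality for $\phi(u)$,
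$$\int_{D'\cap\{\kappa<|u|<2\kappa\}}|\nabla u|^p=O(\kappa^{1-\gamma}),\qquad|D'\cap\{|u|\ge2\kappa\}|=O\big(\kappa^{-(p-1+\gamma)d'}\big).\tag{5.9}$$
Hölder's inequality bounds the integral of $|V|$ over $D'\cap\{\kappa<|u|<2\kappa\}$ by $O(\kappa^{-\gamma-(d'-1)/p'})$. Summing over dyadic $\kappa$, the assumption holds on $D'$ with $\gamma+(d'-1)/p'$ in place of $\gamma$.

After finitely many steps $\gamma>1$, and the first bound in (5.9) is summable over dyadic $\kappa$. So $u\in W^{1,p}_{\rm loc}(\Omega)$, and $h:=u$ is $p$-harmonic. ∎

## 6. Percentile Poincaré inequality and polynomial replacement

In Sections 6 and 7 and in §8.1, $f\in H^q$ is smooth, and $u$ solves (1.1) in a neighborhood of a cube $P_*$. Thus $u\in C^1(P_*)$ and $V\in W^{1,2}(P_*)$. The fields $U_\nu$ and the function $\Gamma$ are those of Lemma 4.1. For cubes $P\subseteq P_*$, set
$$G:=\mathcal N_{P_*}V\in L^2(P_*),\qquad\Lambda_P(x):=\sup_{x\in R\subseteq P}\langle G\rangle_{r,R}.$$
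The function $\Lambda_P$ is lower semicontinuous on $P$. Since $X(V;R)\le\inf_RG$, and by the weak type inequality for $\mathrm M$,
$$\mathcal N_PV\le\Lambda_P,\qquad|\{\Lambda_P>\lambda\}|\lesssim\lambda^{-r}\int_PG^r.\tag{6.1}$$
Write $\pi_x(y):=u(x)+\nabla u(x)\cdot(y-x)$.

### 6.1. The Poincaré inequality

The next lemma plays the role of the percentile Poincaré inequalities of [DP]. When $p$ is near one, $\nabla u$ is a high power of $V$, and $\Lambda_P$ does not control its averages.

**Lemma 6.1.** *Let $x\in R\subseteq P$, $\Lambda_P(x)\le\lambda$ and $\ell=\ell(R)$. Then*
$$\langle V-V(x)\rangle_{t,R}\lesssim\lambda\ell,\qquad(u-\pi_x)^{*,R}(\tfrac14)\lesssim\ell\,\varpi(V(x),\lambda\ell).$$

*Proof.* The first bound follows from (2.2) and from (2.3) with $n=d$ and $s=r$.

Let $v:=u-\pi_x$, $\varpi:=\varpi(V(x),\lambda\ell)$ and $g:=1+|V-V(x)|/(\lambda\ell)$. By (4.1), $|\nabla v|\lesssim\varpi g^b$. Let $I\subset R$ be a segment of length $\ell$ parallel to an axis. As $V$ is continuous, (2.2) holds at all points of $I$. Since $r/(1-r)>b$, inequality (2.3) with $n=1$ gives $\langle g\rangle_{b,I}\lesssim\langle g\rangle_{r,I}+\langle G/\lambda\rangle_{r,I}$. With $\epsilon:=r/b$, it follows that
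$$\Big(\frac{\operatorname{osc}_Iv}{\ell\varpi}\Big)^{\epsilon}\lesssim\langle g^r+(G/\lambda)^r\rangle_I.$$
The average of the right side over all such segments is $\lesssim1$. Joining two points of $R$ by $d$ coordinate segments, we conclude that the average of $|v(y)-v(y')|^\epsilon$ over $R\times R$ is $\lesssim(\ell\varpi)^\epsilon$. So $\langle v-c_R\rangle_{\epsilon,R}\lesssim\ell\varpi$ for some constant $c_R$.

Apply this to nested cubes $R=R_0\supset R_1\supset\cdots$ containing $x$, with $\ell(R_j)=2^{-j}\ell$. Then $|c_{R_j}-c_{R_{j+1}}|\lesssim2^{-j}\ell\varpi$, and $c_{R_j}\to v(x)=0$. Therefore $\langle v\rangle_{\epsilon,R}\lesssim\ell\varpi$, and Chebyshev's inequality concludes. ∎

### 6.2. The replacement

**Proposition 6.2.** *Assume that $F:=\{x\in P:\Lambda_P(x)\le\lambda\}$ is not empty. There is $\tilde u\in C^1(P)$ such that $\widetilde V:=A(\nabla\tilde u)$ belongs to $W^{1,1}(P)$ and*

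(i) *$|\widetilde V(y)-V(x)|\lesssim\lambda|x-y|$ for $x\in F$ and $y\in P$, so that $\widetilde V=V$ on $F$;*

(ii) *$\|\widetilde V-V\|_{L^t(P)}\lesssim\lambda|P\setminus F|^{1/t+1/d}$;*

(iii) *$\|\nabla\widetilde V\|_{L^1(P\setminus F)}\lesssim\lambda|P\setminus F|$.*

*Proof.* *Comparison of polynomials.* By (2.2), $V$ is Lipschitz on the closed set $F$ with constant $\lesssim\lambda$. Let $x,x'\in F$, and let $R\subseteq P$ contain both, with $\ell(R)\sim|x-x'|$. Apply Lemma 6.1 at $x$ and at $x'$. It shows that $|\pi_x-\pi_{x'}|\lesssim\ell(R)\varpi(V(x),\lambda\ell(R))$ on at least half of $R$. This function is affine, so the bound holds on all of $R$. Consequently, if $|x-x'|+|y-x|\lesssim\rho$,
$$|\pi_x(y)-\pi_{x'}(y)|+\rho\,|\nabla\pi_x-\nabla\pi_{x'}|\lesssim\rho\,\varpi(V(x),\lambda\rho).\tag{6.2}$$

*Construction.* Let $\{W\}$ be the Whitney cubes of $\mathbb R^d\setminus F$, as in [S1, Chapter VI]. Let $W^*:=\frac98W$, and let $x_W\in F$ be a point nearest to $W$. Let $\theta_W$ be the rescaling to $W^*$ of $\prod_i(1-y_i^2)_+^3$, and $\varphi_W:=\theta_W/\sum_{W'}\theta_{W'}$. Set
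$$\tilde u:=u\ \text{ on }F,\qquad\tilde u:=\sum_W\varphi_W\pi_{x_W}\ \text{ off }F.$$
This is Whitney's extension of the first order jet of $u$. Thus $\tilde u\in C^1$ and $\nabla\tilde u=\nabla u$ on $F$.

Only the cubes with $W^*\cap P\ne\varnothing$ matter below. For these, $|2W\cap P|\gtrsim|W|$. The cubes $2W$ miss $F$ and have bounded overlap, so
$$\sum_W|W|\lesssim|P\setminus F|.\tag{6.3}$$
Write $\ell=\ell(W)$, $z=V(x_W)$. By (6.2), on $W^*$,
$$|\nabla\tilde u-\nabla u(x_W)|+\ell\,|\nabla^2\tilde u|\lesssim\varpi(z,\lambda\ell).\tag{6.4}$$
By (4.1), $|\widetilde V-z|\lesssim\lambda\ell$ on $W^*$, and (i) follows.

There is a cube in $P$, of sidelength $\lesssim\ell$, containing $x_W$ and $W\cap P$. Lemma 6.1 on this cube gives $\int_{W\cap P}|V-\widetilde V|^t\lesssim(\lambda\ell)^t|W|$. Summing with (6.3), which also bounds each $\ell^d$, proves (ii).

*Derivatives.* We claim that $\widetilde V\in W^{1,1}(W^*)$ and
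$$\int_{W^*}|\nabla\widetilde V|\lesssim\lambda|W|.\tag{6.5}$$
If $|z|\ge C\lambda\ell$ with $C$ large, then $|\widetilde V|\sim|z|$ on $W^*$. By (6.4), $|\nabla\widetilde V|\lesssim|z|^{2-p'}|\nabla^2\tilde u|\lesssim\lambda$ there.

Otherwise $|\widetilde V|\lesssim\lambda\ell$ on $W^*$. Split $W^*$ into boundedly many boxes on which $\tilde u$ is a rational function of bounded degree. On a coordinate segment in such a box, $\nabla\tilde u$ vanishes identically or at boundedly many points. Away from these points, the derivative of a component of $\widetilde V$ along the segment is $|\nabla\tilde u|^{p-4}$ times a rational function of bounded degree. So each component is continuous, and is smooth and monotone on boundedly many intervals. It is therefore absolutely continuous with variation $\lesssim\lambda\ell$, and (6.5) follows from Fubini's theorem.

Finally, let $V'$ be an extension of $V|_F$ with Lipschitz constant $\lesssim\lambda$. Then $|\widetilde V-V'|\lesssim\lambda\ell(W)$ on $W^*$. By (6.5), the gradient of $\varphi_W(\widetilde V-V')$ has $L^1$ norm $\lesssim\lambda|W|$. By (6.3), the series $\widetilde V-V'=\sum_W\varphi_W(\widetilde V-V')$ converges in $W^{1,1}(P)$, and (iii) holds. ∎

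## 7. Local approximation

For a dyadic cube $R$ with $3R\subseteq P_*$, let
$$X_R:=X(V;3R),\qquad Y_R:=\ell(3R)^{-1}\langle V\rangle_{3R},$$
so that $X_R\le2Y_R$.

### 7.1. Nondegenerate cubes

**Proposition 7.1.** *There is $C_1=C_1(d,p)\ge1$ with the following property. For each $L\ge1$ there is $L_1\ge1$ such that, if*
$$x\in R,\qquad\Lambda_{3R}(x)\le L\lambda,\qquad\Gamma(x)\le\lambda,\qquad Y_R\ge L_1\lambda,$$
*then $X_{R'}\le C_1(X_R+\lambda)$ for every dyadic cube $R'$ with $x\in R'\subseteq R$.*

*Proof.* Let $R=R_0\supset R_1\supset\cdots$ be the dyadic cubes containing $x$. Let $P_j:=3R_j$ and $\ell_j:=\ell(P_j)$, so that $P_{j+1}\subseteq\frac23P_j$. Set
$$\alpha:=\frac13\Big(\frac rt+\frac rd-1\Big)\in\Big(0,\frac13\Big),\qquad\varepsilon_j:=\frac{L\lambda\ell_j}{|V(x)|}.$$
By Lemma 6.1, $|V(x)|\ge(L_1-CL)\lambda\ell_0$. Choose $L_1$ so large that $L\varepsilon_0^\alpha\le1$. Let $\nu:=V(x)/|V(x)|$.

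*Linearization.* Apply Proposition 6.2 on $P_j$ at height $L\lambda\varepsilon_j^{-1/3}$. Then $x\in F$, and $|P_j\setminus F|\lesssim\varepsilon_j^{r/3}|P_j|$ by (6.1). Parts (i) and (ii) give
$$\sup_{P_j}|\widetilde V-V(x)|\lesssim\varepsilon_j^{2/3}|V(x)|,\qquad\langle\widetilde V-V\rangle_{t,P_j}\lesssim L\lambda\ell_j\varepsilon_j^\alpha.$$
By (4.2), $\widetilde V$ equals $\mathsf A_\nu$ applied to a gradient, up to an error $\lesssim\varepsilon_j^{4/3}|V(x)|=L\lambda\ell_j\varepsilon_j^{1/3}$. Therefore, on $P_j$,
$$V=\mathsf A_\nu\nabla w+E,\qquad\langle E\rangle_{t,P_j}\lesssim2^{-j\alpha}\lambda\ell_j.$$
The linear Calderón–Zygmund estimate provides $z$ with $\operatorname{div}\mathsf A_\nu\nabla z=\operatorname{div}(\mathbf 1_{P_j}E)$ and $\|\nabla z\|_{L^t}\lesssim\|E\|_{L^t(P_j)}$. Let $H_j:=\mathsf A_\nu\nabla(w+z)-U_\nu$. Inside $P_j$ we have $\operatorname{div}H_j=0$ and $\operatorname{curl}\mathsf A_\nu^{-1}H_j=0$. So the components of $H_j$ solve $\operatorname{div}\mathsf A_\nu\nabla H=0$, and
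$$\langle V-U_\nu-H_j\rangle_{P_j}\lesssim2^{-j\alpha}\lambda\ell_j.\tag{7.1}$$

*Telescoping.* Recall that $X(U_\nu;P_j)\le\Gamma(x)\le\lambda$. Interior estimates for the constant coefficient equation and (7.1) give
$$\sup_{P_1}|\nabla H_0|\lesssim X(H_0;P_0)\lesssim X_R+\lambda,\qquad\sup_{P_{j+2}}|\nabla(H_{j+1}-H_j)|\lesssim2^{-j\alpha}\lambda.$$
Summing, $\sup_{P_{j+1}}|\nabla H_j|\lesssim X_R+\lambda$ for all $j$. A last use of (7.1) yields $X_{R_{j+1}}\lesssim X_R+\lambda$. ∎

### 7.2. Degenerate cubes

Let $J>B\ge1$ and $\lambda>0$. Call a dyadic cube $S$ *tame* if
$$(\Lambda_{3S})^{*,3S}(B/J)\le J\lambda,\qquad\Gamma^{*,3S}(1/J)\le\lambda/J.$$

**Proposition 7.2.** *Given $a,B\ge1$ and $\varepsilon>0$, there is $J>B$, depending only on these and on $d,p$, with the following property. If $S$ is tame and $Y_S\le a\lambda$, there is a $p$-harmonic function $h$ in the interior of $\frac52S$ with*
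$$\langle V-A(\nabla h)\rangle_{\frac52S}\le\varepsilon\lambda\ell(S).$$

*Proof.* Otherwise there are counterexamples for a sequence $J\to\infty$. Rescale them so that $\lambda=1$ and $S$ is the unit cube. Apply Proposition 6.2 on $P:=3S$ at height $J$. As $|P\setminus F|\lesssim B/J$, part (ii) and Hölder's inequality give
$$\|\widetilde V-V\|_{L^1(P)}\lesssim J(B/J)^{1+1/d}\to0.\tag{7.2}$$
Let $\tilde f:=\operatorname{div}\widetilde V$. By part (iii), $\|\tilde f\|_{L^1(P\setminus F)}\lesssim B$. Almost everywhere on $F$ we have $\tilde f=f$, and $|f|\lesssim\min\{J,\Gamma\}$ by §2.2. Hence
$$\|\tilde f\|_{L^1(F)}\lesssim J^{-1}+J\,|P\cap\{\Gamma>1/J\}|\lesssim1.$$
Moreover $X(U_\nu;P)\le\inf_P\Gamma\le1/J$, so $f\to0$ as distributions in the interior of $P$, by (2.1). By (7.2), the same holds for $\tilde f$.

Theorem C therefore applies to the functions $\tilde u$. Together with (7.2), it shows that a subsequence of the fields $V$ converges in $L^1(\frac52S)$ to the stress field of a $p$-harmonic function. This is a contradiction. ∎

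## 8. The stopping argument

### 8.1. A level set inequality

Let $P_*=2Q$ and $1\le\rho<\rho'\le2$. Set
$$\Lambda:=\big(\mathrm M(G^r\mathbf 1_{\rho'Q})\big)^{1/r},\qquad\lambda_0:=C_0(\rho'-\rho)^{-d-1}X(V;2Q),$$
where $C_0$ is a large dimensional constant. We may assume $\lambda_0>0$, as otherwise $G=0$.

**Proposition 8.1.** *There is $C_2=C_2(d)\ge1$ such that, for every $K\ge K_0(d,p)$, there is $J=J(d,p,K)>1$ for which*
$$|\rho Q\cap\{G>C_2K\lambda\}|\lesssim\frac{|\{\Lambda>\lambda\}|}{K^2}+|\{\Lambda>K^4\lambda\}|+\frac J{K^2}|\{\Lambda>J\lambda\}|+J|\{\Gamma>\lambda/J\}|$$
*for all $\lambda\ge\lambda_0$. The implied constant does not depend on $K$.*

*Proof.* *Parameters.* Let $L:=K^4$ and $B:=K^2$, and let $L_1$ be given by Proposition 7.1. Let $j_0:=\lceil K^2L_1^3\rceil$ and $\varepsilon:=c_d2^{-j_0(d+1)}$, with $c_d$ a small dimensional constant. Let $J$ be given by Proposition 7.2 with $a=L_1$.

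Fix a dyadic length $\ell_*$ with $16\ell_*>(\rho'-\rho)\ell(Q)\ge8\ell_*$. Let $\mathcal D_*$ consist of the dyadic cubes of sidelength $\ell_*$ meeting $\rho Q$, and of their dyadic subcubes. For $R\in\mathcal D_*$ we have $3R\subseteq\rho'Q$, so that $\Lambda_{3R}\le\Lambda$. By the choice of $C_0$, $X(V;R)\le\lambda_0$ for every cube $R\subseteq2Q$ with $\ell(R)\ge\ell_*/2$. Define
$$\mathcal E:=\{\Lambda>L\lambda\}\cup\{\Gamma>\lambda\}\cup\big\{\mathrm M\mathbf 1_{\{\Lambda>J\lambda\}}>B/J\big\}\cup\big\{\mathrm M\mathbf 1_{\{\Gamma>\lambda/J\}}>1/J\big\}.$$
Its measure is controlled by the last three terms in the statement. Every cube of $\mathcal D_*$ not contained in $\mathcal E$ is tame.

*Packing.* For $1\le a\le L_1$, let $\mathcal F_a$ be the family of tame cubes $S\in\mathcal D_*$ which satisfy $Y_S\le a\lambda$ and have a child $R$ with $Y_R>\lambda$. We claim that
$$\sum_{S\in\mathcal F_a,\ S\subseteq S_0}|S|\lesssim a^3|S_0|,\qquad S_0\in\mathcal D_*.\tag{8.1}$$
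Let $S\in\mathcal F_a$ and $m:=\lambda\ell(S)$. The child gives $\int_{2S}|V|\ge m|S|$. Let $W=A(\nabla h)$ be given by Proposition 7.2. By Lemma 4.2, $\langle W\rangle_{2,2S}\lesssim am$. Thus, if $N$ is a large multiple of $a^2$,
$$\int_{2S\cap\{|V|>Nm\}}|V|\le2\int_{2S}|V-W|+\frac4{Nm}\int_{2S}|W|^2\le\frac{m|S|}4.$$
The points where $|V|\le2^{-d-2}m$ also contribute at most $m|S|/4$ to $\int_{2S}|V|$. So the set
$$E_S:=2S\cap\{2^{-d-2}\lambda\ell(S)<|V|\le N\lambda\ell(S)\}$$
has measure at least $|S|/(2N)$. The value of $|V|$ at a point of $E_S$ determines $\ell(S)$ up to $O(\log N)$ choices. Hence these sets have overlap $O(\log N)$, and (8.1) follows.

*One cube.* Let $S\in\mathcal D_*$ with $X_S\le2\lambda$. For $x\in S$, let $S=R_0\supset R_1\supset\cdots$ be the dyadic cubes containing $x$. Let $\mathcal B(S)$ be the set of $x\in S\setminus\mathcal E$ for which there is $i\ge1$ with
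$$X_{R_i}>K\lambda,\qquad Y_{R_j}>\lambda\quad\text{for }1\le j\le i.$$
We claim that
$$|\mathcal B(S)|\lesssim K^{-2}|S|.\tag{8.2}$$
Assume that $\mathcal B(S)$ is not empty. Then $S$ is tame, and $Y_S<L_1\lambda$ by Proposition 7.1, provided $K>3C_1$. Let $W$ be given by Proposition 7.2. By Lemma 4.2 with $z=V_{3S}$, we have $\langle\nabla W\rangle_{2,2S}\lesssim\lambda$. For a small $c>0$, discard the set where $\mathrm M(\mathbf 1_{2S}\nabla W)>cK\lambda$, whose measure is $\lesssim c^{-2}K^{-2}|S|$.

At a remaining point $x\in\mathcal B(S)$, the Poincaré inequality and the choice of $\varepsilon$ give $X_{R_j}\lesssim(cK+1)\lambda$ for $0\le j\le j_0$. Fix $c$ and $K_0$, depending on $d,p$, so that $C_1(X_{R_j}+\lambda)\le K\lambda$ for these $j$. Then $i>j_0$, and Proposition 7.1 forces $Y_{R_j}<L_1\lambda$ for $j\le j_0$.

Thus $R_0,\dots,R_{j_0-1}$ all belong to $\mathcal F_{L_1}$. By (8.1), the points with this property have measure $\lesssim L_1^3|S|/j_0\le K^{-2}|S|$. This proves (8.2).

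*Conclusion.* Let $\mathcal T$ be the family of maximal cubes $T\in\mathcal D_*$ with $X_T>\lambda$. They are disjoint and contained in $\{\Lambda>\lambda\}$. As $\lambda\ge\lambda_0$, their parents belong to $\mathcal D_*$ and satisfy $X_{\widehat T}\le\lambda$.

Let $x\in\rho Q\setminus\mathcal E$ with $G(x)>C_2K\lambda$. A cube realizing this inequality has sidelength less than $\ell_*/2$. It is contained in $3R$ for some $R\in\mathcal D_*$ of comparable size with $x\in R$. If $C_2$ is large, then $X_R>K\lambda$. In particular $Y_R>\lambda$, and $R\subseteq T$ for some $T\in\mathcal T$.

Let $S$ be the smallest dyadic cube with $R\subsetneq S\subseteq\widehat T$ and $Y_S\le\lambda$, or let $S:=\widehat T$ if there is none. Then $x\in\mathcal B(S)$, and either $S=\widehat T$ or $S\in\mathcal F_1$. By (8.2) and by (8.1) with $a=1$, the set of such points has measure
$$\lesssim K^{-2}\sum_{T\in\mathcal T}|\widehat T|\lesssim K^{-2}|\{\Lambda>\lambda\}|.\qquad∎$$

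### 8.2. Proof of Theorem A

Let $\frac{1+r}2\le q\le1$. For $0<\beta\le\infty$, let $\Theta(\lambda):=\min\{\lambda^q,\beta\lambda^{3/2}\}$. We prove, for $q$ close to one and uniformly in $\beta$, that
$$\int_Q\Theta(\mathcal N_{2Q}V)\lesssim\|f\|_{H^q}^q+|Q|\,\Theta\big(X(V;2Q)\big).\tag{8.3}$$
Theorem A is the case $\beta=\infty$.

*Smooth data.* For $s\ge1$ we have $s^q\Theta(\lambda)\le\Theta(s\lambda)\le s^{3/2}\Theta(\lambda)$. Let
$$\mathcal I(g):=\int_0^\infty|\{g>\lambda\}|\,\Theta(\lambda)\frac{d\lambda}\lambda\sim\int\Theta(g).$$
The weak type inequality gives $|\{\Lambda>\lambda\}|\lesssim\lambda^{-r}\int_{\rho'Q\cap\{G>c\lambda\}}G^r$. Hence $\mathcal I(\Lambda)\lesssim\mathcal I(G\mathbf 1_{\rho'Q})$, uniformly in $q$ and $\beta$, because $q-r\ge\frac{1-r}2$.

Integrate Proposition 8.1 against $\Theta(\lambda)\,d\lambda/\lambda$, using the trivial bound for $\lambda<\lambda_0$. We obtain
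$$\mathcal I(G\mathbf 1_{\rho Q})\le CK^{3/2}\big(K^{-2}+K^{-4q}+K^{-2}J^{1-q}\big)\,\mathcal I(G\mathbf 1_{\rho'Q})+C_K\Big(\|\Gamma\|_{L^q}^q+|Q|\Theta(\lambda_0)\Big),$$
where $C$ depends only on $d,p$. Choose $K\ge K_0$ with $4CK^{-1/2}\le\frac12$. This fixes $J$. Then choose $q_0\in[\frac{1+r}2,1)$ with $J^{1-q_0}\le2$.

For $q>q_0$, the first coefficient is at most $\frac12$. The left side is finite because $G\in L^2(2Q)$, and $\Theta(\lambda_0)\lesssim(\rho'-\rho)^{-3(d+1)/2}\Theta(X(V;2Q))$. The iteration lemma and Lemma 4.1 give (8.3).

*General data.* Let $D$ be an open cube with $2Q\subset D\Subset\Omega$. Let $\eta_k$ be standard mollifiers and $f_k:=f*\eta_k$, so that $\|f_k\|_{H^q}\lesssim\|f\|_{H^q}$. In $D$ we have $f_k=\operatorname{div}(V*\eta_k)$, and $V*\eta_k\to V$ in $L^{p'}(D)$.

Let $u_k\in u+W^{1,p}_0(D)$ solve $\Delta_pu_k=f_k$. Testing with $u_k-u$ and using the monotonicity of $A$ gives $\nabla u_k\to\nabla u$ in $L^p(D)$. Hence $V_k:=A(\nabla u_k)\to V$ in $L^1(D)$, and $\mathcal N_{2Q}V\le\liminf\mathcal N_{2Q}V_k$. Fatou's lemma gives (8.3). ∎

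### 8.3. Proofs of Theorem B and Corollary B.1First,
$$\langle V\rangle_Q=O\big(\ell(Q)^{1-d}\big)\qquad\text{as }\ell(Q)\to\infty.$$
If $p\ge d$, this follows from $V\in L^{p'}$. If $p<d$, normalize $u$ so that $u\in L^{p^*}$. Testing with $T_\kappa u$ gives $\|\nabla T_\kappa u\|_{L^p}^p\le\kappa\|f\|_{L^1}$. The argument of Lemma 4.3, with the Sobolev exponent $p^*$, then gives $V\in L^{d',\infty}$, which suffices.

For $\beta<\infty$, the last term of (8.3) is therefore $O(\beta|Q|^{-1/2})$. Let $Q$ increase to $\mathbb R^d$, and then let $\beta\to\infty$. Monotone convergence gives $\|\mathcal NV\|_{L^q}\lesssim\|f\|_{H^q}$. Conversely, $\|f\|_{H^q}\lesssim\|\nabla V\|_{H^q}\lesssim\|\mathcal NV\|_{L^q}$ by (2.1). Finally, (2.2) and (2.3) give $\|V-V_Q\|_{L^{q^*}(Q)}\lesssim\|\mathcal NV\|_{L^q}$, and $V_Q\to0$ as $Q$ increases to $\mathbb R^d$. This proves Theorem B. Theorem I follows from Theorems A and B with $q=1$, and from §2.2.

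For the corollary, let $f_k\to f$ in $H^q$ be finite sums of atoms. Each $f_k$ is the divergence of a field in $L^{p'}$, by the size bound in the proof of Lemma 4.1. So $\Delta_pu_k=f_k$ has a solution with $\nabla u_k\in L^p$. By Theorem B, the stress fields $V_k$ are bounded in $L^{q^*}$. Summing over the dyadic cubes of sidelength $\ell$,
$$\sum_R\int_R|V_k-(V_k)_R|\le\ell^{d+1}\sum_R\inf_R\mathcal NV_k\le\ell^{d+1-d/q}\|\mathcal NV_k\|_{L^q}.$$
The exponent of $\ell$ is positive, so a subsequence of $V_k$ converges in $L^1_{\rm loc}$. Its limit satisfies $\operatorname{div}V=f$, and (3.1) follows from Fatou's lemma, (2.1) and (2.3). ∎

## 9. Examples and open questions

**Example 9.1 (Cancellation is needed).** Let $\varphi\ge0$ be smooth, radial and supported in the unit ball, with integral one, and let $f_\varepsilon:=\varepsilon^{-d}\varphi(\cdot/\varepsilon)$. For every $p$, the radial solution of (1.1) has $V=c_d\,x|x|^{-d}$ for $|x|\ge\varepsilon$. Thus $\|\nabla V\|_{L^1(B_1)}\gtrsim\log(1/\varepsilon)$, while $f_\varepsilon$ and $V$ remain bounded in $L^1_{\rm loc}$. So $H^1$ cannot be replaced by $L^1$ in Theorem A.

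**Remark 9.2 (Open questions).** The exponent $q_0$ is not explicit, because $J$ is obtained by compactness. Its optimal value for $p\ne2$ remains open. Lemma 6.1 uses $r>1/p$, so the present argument gives $q_0\to1$ as $p\to1$. The proof of Theorem C uses the order structure of scalar solutions, and we do not know whether Theorems A–C hold for the $p$-Laplace system.
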